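\documentclass{article}
\usepackage{amsmath, amsthm, amssymb}
\usepackage{enumerate}

\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\LIP}{LIP}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diag}{diag}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\epsilon}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\numberwithin{equation}{section}

\title{Flat scales and sharp Hilbert distortion of spaces with a Poincar\'e inequality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove a sharp quantitative form of Cheeger's non-embedding theorem. Let $X$ be a complete doubling space with a $2$-Poincar\'e inequality, and let $F$ be a $1$-Lipschitz map from $X$ to Hilbert space. Outside a Carleson family of balls with constant $O(\delta^{-2})$, either a ball is close to a bi-Lipschitz copy of a Euclidean ball, or $F$ compresses a well separated pair of its points by the factor $\delta$. Consequently, unless some weak tangent of $X$ is a normed space, every $\rho$-net in a ball of radius $R$ has Hilbert distortion comparable to $\sqrt{\log(R/\rho)}$, the largest order possible in a doubling space. We also determine the monotone compression rates of such spaces.
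\end{abstract}

\section{Introduction}

Cheeger \cite{Ch99} proved that Lipschitz functions on a doubling space with a Poincar\'e inequality are differentiable almost everywhere. He deduced that such a space has no bi-Lipschitz embedding in Euclidean space unless its tangents are bi-Lipschitz Euclidean almost everywhere. Cheeger and Kleiner \cite{CK09} extended this to Hilbert space and other infinite-dimensional targets. David \cite{Da15} extended the Euclidean result to all doubling Lipschitz differentiability spaces; see also \cite{Sc16, CES26}. His argument isolates the mechanism. The blow-up of a chart is a Lipschitz quotient map, and the blow-up of a Lipschitz map factors through it. So an embedding can exist only if the quotient map is injective.

These theorems concern limits, and they give no rate at which the distortion of finite pieces of the space must grow. Rates are known in special cases. For Hilbert targets the sharp order $\sqrt{\log}$ was found for Laakso-type graphs in \cite{La02, LP01, GKL03}, for the Heisenberg group in \cite{ANT13, LN14}, and for all non-abelian Carnot groups by Ryoo \cite{Ry22}, following Li \cite{Li14}. Slit carpets are treated in \cite{EJ26}. The proofs use a group law or an explicit recursive construction. To our knowledge, no rate was known under Cheeger's hypotheses alone.

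We obtain the optimal rate. In this paper a \textit{PI space} is a complete doubling metric measure space with a $2$-Poincar\'e inequality, and $c_2$ denotes Hilbert distortion.

\begin{thm}\label{distortion}
Let $X$ be a PI space, none of whose weak tangents is isometric to a finite-dimensional normed space. Then there is $C\geq 1$ such that, whenever $0<2\rho\leq R\leq\diam X$ and $N$ is a $\rho$-net in a ball of radius $R$,
$$ C^{-1}\sqrt{\log(R/\rho)}\ \leq\ c_2(N)\ \leq\ C\sqrt{\log(R/\rho)}. $$
\end{thm}

The upper bound holds in every doubling space, by Assouad's construction \cite{As83}. Weak tangents of an Ahlfors $s$-regular space are Ahlfors $s$-regular, so we have the following special case.

\begin{cor}
The conclusion of Theorem \ref{distortion} holds in every Ahlfors regular PI space of non-integer dimension.
\end{cor}

\begin{rmk}
The hypothesis on weak tangents is necessary. If one of them is a normed space, then there are nets of bounded distortion with $R/\rho$ arbitrarily large. The hypothesis holds for non-abelian Carnot groups and for the spaces of Laakso \cite{La00}, Bourdon--Pajot \cite{BP99} and Kleiner--Schioppa \cite{KS17} whose Hausdorff dimension exceeds their topological dimension.
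\end{rmk}

Theorem \ref{distortion} comes from a quantitative differentiation theorem that holds in every PI space. The coordinates in (i) are described in Definition \ref{flatdef}.

\begin{thm}\label{main}
Let $(X,d,\mu)$ be a PI space and let $0<\eps\leq 1/4$. There are $L\geq1$, depending only on the data of $X$, and $C_\eps$, depending only on the data and $\eps$, with the following property.

Let $F$ be a $1$-Lipschitz map from $X$ to a Hilbert space $H$, and let $\delta\colon(0,\infty)\to[0,1]$ be monotone. Then there is a Borel set $\mathcal{B}\subseteq X\times(0,\diam X)$ with
\begin{equation}\label{carleson}
\int_0^R\int_{B(x_0,R)}\delta(r)^2\,1_{\mathcal B}(x,r)\,d\mu(x)\,\frac{dr}{r}\leq C_\eps\,\mu(B(x_0,R))
\end{equation}
for all $x_0\in X$ and $R>0$, such that every $(x,r)\notin\mathcal B$ with $0<r<\diam X$ satisfies at least one of the following.
\begin{enumerate}[\normalfont (i)]
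\item There are $(L,\eps)$-coordinates $\Phi\colon B(x,r)\to\R^m$ and a linear map $\mathcal A\colon\R^m\to H$ with $\|\mathcal A\|\leq L$ such that
$$|F(y)-F(z)-\mathcal A(\Phi(y)-\Phi(z))|\leq\eps r\quad\text{for all }y,z\in B(x,r).$$
\item There are $y,z\in B(x,2r)$ with $d(y,z)\geq\eps r$ and $|F(y)-F(z)|<\delta(r)\,r$.
\end{enumerate}
\end{thm}

The case of constant $\delta$ gives Theorem \ref{distortion}. Variable $\delta$ gives the exact range of monotone compression rates (Corollary \ref{compression}), extending the Hilbert case of a theorem of Lafforgue and Naor \cite{LN14} on the Heisenberg group. We also obtain results for graphs and a uniform rectifiability theorem for PI subsets of Hilbert space.

\subsection{Notation and definitions}

Balls $B(x,r)$ are open. We write $[f]_U$ for the $\mu$-average of $f$ over $U$. The Lipschitz constant of $u$ is $\LIP(u)$, and $\Lip u(x)=\limsup_{y\to x}|u(y)-u(x)|/d(x,y)$. The norm $\|\cdot\|$ of a linear map is the operator norm.

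\begin{definition}
A complete metric measure space $(X,d,\mu)$ with more than one point is a \textit{PI space} if balls have finite positive measure and there is $C_P\geq1$ such that $\mu(B(x,2r))\leq C_P\,\mu(B(x,r))$ and
$$ \big[\,|u-[u]_{B(x,r)}|\,\big]_{B(x,r)}\leq C_P\, r\,\big[(\Lip u)^2\big]_{B(x,C_Pr)}^{1/2} $$
for all balls and all Lipschitz functions $u$. We call $C_P$ the \textit{data} of $X$.
\end{definition}

PI spaces are proper and quasiconvex. In Sections \ref{prelim}--\ref{mainproof}, the letters $C$ and $c$ denote positive constants that depend only on the data and may change from line to line.

\begin{definition}\label{flatdef}
A map $\Phi\colon B(x,r)\to\R^m$, with $1\leq m\leq L$, gives \textit{$(L,\eps)$-coordinates} if
$$ L^{-1}d(y,z)-\eps r\leq|\Phi(y)-\Phi(z)|\leq L\,d(y,z)+\eps r\quad\text{for all }y,z\in B(x,r), $$
and every point of $B(\Phi(x),r/L)$ is within $\eps r$ of the image of $\Phi$. A ball that has such coordinates is \textit{$(L,\eps)$-flat}.
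\end{definition}

A \textit{weak tangent} of $X$ is a complete pointed Gromov--Hausdorff limit of spaces $(X,r_j^{-1}d,x_j)$, with $0<r_j\leq\diam X$. It is a weak tangent \textit{at infinity} if $r_j\to\infty$. A \textit{$\rho$-net} in a set is a maximal $\rho$-separated subset. The \textit{Hilbert distortion} $c_2(N)$ is the infimum of those $D$ for which some map $f$ from $N$ to a Hilbert space satisfies $d(y,z)/D\leq|f(y)-f(z)|\leq d(y,z)$.

\subsection{Outline of the proof of Theorem \ref{main}}

On each dyadic cube $Q$ we replace $F$ by the harmonic map with the same boundary values. Its average energy is a positive operator $M_Q$ on $H$, and these operators form a bounded submartingale. We apply the concave function $\log\det(I+\lambda^{-2}M)$ to them, with $\lambda$ a small multiple of $\delta$. This function is at most $C\lambda^{-2}$, and it detects relative changes of $M_Q$ in every direction where $F$ has slope at least $\lambda$. So, outside a Carleson family with constant $C\lambda^{-2}$, the map $F$ is within $C\lambda$ of an affine function of a harmonic map $\Phi\colon Q\to\R^m$ whose energy matrix is nearly the identity on subcubes. Such a $\Phi$ is a Lipschitz quotient map up to a small error, as in \cite{Da15, Sc16}.

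Suppose $\Phi$ nearly identifies two distant points. This alone does not show that $F$ compresses a pair by the factor $\delta$, because the error in $\Phi$ may be much larger than $\delta$. We must show that the images of two balls overlap at resolution $\delta$. For this we smooth a function separating the two images by the heat flow on $\R^m$. Harmonicity shows that the function keeps separating them until it is smooth at the scale of the balls, which is impossible. At time $s$ only slopes larger than $\lambda/\sqrt s$ matter. These are controlled better as $s$ decreases, so the errors can be summed without losing a logarithm.

Several ingredients have precedents. Harmonic approximation at most scales comes from \cite{Ch99}. Determinants of Gram matrices of harmonic functions appear in \cite{CM97, Kl10}. The heat flow argument is a form of Lindeberg's interpolation. It serves as a finite-scale substitute for the absolute continuity theorem of \cite{DMR17}.

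\begin{rmk}
The proof uses the linearity of harmonic replacement. It does not cover spaces that have only a $p$-Poincar\'e inequality with $p>2$. Nor does it cover general uniformly convex targets, which are treated for groups in \cite{LN14, Ry22}. We leave both extensions open.
\end{rmk}

Section \ref{prelim} collects known facts, and Section \ref{energy} counts the cubes on which the energy matrices change. Sections \ref{quotient} and \ref{separation} study the remaining cubes. The two theorems are proved in Section \ref{mainproof}, and Section \ref{additional} contains the applications.

\section{Harmonic functions and dyadic cubes}\label{prelim}

By \cite[Section 4]{Ch99}, $X$ has a measurable cotangent bundle with fibres of dimension at most $C$. The fibres carry inner products such that $c\Lip u\leq|du|\leq C\Lip u$ almost everywhere, for each Lipschitz $u$. The differential extends to the Sobolev space $W^{1,2}$, where it is local and obeys the product and chain rules.

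For an open set $U$, let $W_0(U)$ be the closure in $W^{1,2}$ of the Lipschitz functions with compact support in $U$. A function $u\in W^{1,2}(U)$ is \textit{harmonic} if $\int\langle du,d\varphi\rangle\,d\mu=0$ for all $\varphi\in W_0(U)$. We use the following standard facts; see \cite[Chapters 5 and 8, Appendix B.2]{BB11}. If $r<\frac13\diam X$, then
\begin{equation}\label{friedrichs}
\int|g|^2\,d\mu\leq Cr^2\int|dg|^2\,d\mu\qquad\text{for }g\in W_0(B(x,r)).
\end{equation}
Harmonic functions have continuous representatives. There is $A\geq2$, depending only on the data, such that every $u$ harmonic in $B(x,Ar)$ satisfies
\begin{align}
\int_{B(x,r)}|du|^2\,d\mu&\leq Cr^{-2}\int_{B(x,2r)}|u-u(x)|^2\,d\mu,\label{cacc}\\
\sup_{y,z\in B(x,r)}|u(y)-u(z)|&\leq Cr\,\big[|du|^2\big]_{B(x,Ar)}^{1/2},\label{osc}\\
\sup_{B(x,Ar)}(u-u(x))&\geq cr\,\big[|du|^2\big]_{B(x,r)}^{1/2}.\label{ascent}
\end{align}
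The first is Caccioppoli's inequality. The second combines local boundedness with the Poincar\'e inequality. The third follows from \eqref{cacc} and Harnack's inequality for $(\sup_{B(x,Ar)}u)-u$.

Since $X$ is separable, we may assume that $H=\ell^2$. For a Sobolev map $u=(u_i)$ into $H$ or $\R^m$, let $\Gamma(u)$ be the positive operator with entries $\langle du_i,du_j\rangle$, and put $|du|^2=\tr\Gamma(u)$. If $u$ is Lipschitz, then almost everywhere $\Gamma(u)$ has rank at most $C$ and norm at most $C\LIP(u)^2$. Hence $|du|\leq C\LIP(u)$.

A map is harmonic if its coordinates are. Inequalities \eqref{friedrichs} and \eqref{cacc} extend to maps by summation. Applying \eqref{osc} to $\langle u,\xi\rangle$ for unit vectors $\xi$ gives a bound in terms of the operator norm rather than the trace:
\begin{equation}\label{vecosc}
\sup_{y,z\in B(x,r)}|u(y)-u(z)|\leq Cr\,\big\|[\Gamma(u)]_{B(x,Ar)}\big\|^{1/2}.
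\end{equation}

We also use Christ's cubes \cite[Theorem 11]{Chr90}. There are $\vartheta,c_0,\kappa\in(0,1)$, depending only on the data, and families $\mathcal D_k$, $k\in\mathbb Z$, of disjoint open sets with the following properties. Each $\mathcal D_k$ covers almost all of $X$, and each cube of $\mathcal D_{k+1}$ lies in one of $\mathcal D_k$. Put $\ell(Q)=\vartheta^k$ for $Q\in\mathcal D_k$. Then $Q$ has diameter at most $C\ell(Q)$, contains a ball of radius $2c_0\ell(Q)$, and satisfies
\begin{equation}\label{thin}
\mu\{y\in Q:\dist(y,X\setminus Q)\leq t\ell(Q)\}\leq Ct^\kappa\mu(Q)\qquad(t>0).
\end{equation}

In the construction, the centres of these balls may be any chosen $\vartheta^k$-nets in $X$. A $c_0\vartheta^k$-net splits into at most $C$ sets that are $\vartheta^k$-separated, and each of these extends to a $\vartheta^k$-net. We can therefore fix at most $C$ systems of cubes such that
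\begin{equation}\label{adjacent}
\text{each ball }B(x,c_0\vartheta^k)\text{ lies in a cube of generation }k\text{ of some system.}
\end{equation}
We call generation $k$ \textit{admissible} if $\vartheta^k\leq c\diam X$, where $c$ is small enough for \eqref{friedrichs} to apply to balls containing its cubes. Only admissible generations are used below.

\section{Energy matrices}\label{energy}

Fix a $1$-Lipschitz map $F\colon X\to H$ and one system of cubes. For a cube $Q$, let $h_Q$ be the harmonic map on $Q$ with $F-h_Q\in W_0(Q)$. It exists by \eqref{friedrichs}, and each of its components minimizes energy for its boundary values. Put
$$ M_Q=[\Gamma(h_Q)]_Q,\qquad\text{so that}\qquad\tr M_Q\leq\big[|dF|^2\big]_Q\leq C. $$

Let $\mathcal C_n(Q)$ be the set of cubes $n$ generations below $Q$. We write $\E_n$ for the average over $Q'\in\mathcal C_n(Q)$ with weights $\mu(Q')/\mu(Q)$. Define $u_n\in W_0(Q)$ by
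$$u_n=(F-h_Q)-\sum_{Q'\in\mathcal C_n(Q)}(F-h_{Q'}),$$
where each term in parentheses is extended by zero outside its cube. Thus $h_Q+u_n=h_{Q'}$ on $Q'$. Every component of $h_Q$ is orthogonal in energy to every component of $u_n$. Therefore
\begin{equation}\label{submart}
\E_nM_{Q'}=M_Q+G_n,\qquad\text{where }G_n=[\Gamma(u_n)]_Q\geq0.
\end{equation}

For $\nu>0$ and a positive trace class operator $M$, set
$$\Psi_\nu(M)=\log\det(I+\nu^{-2}M),$$
using the Fredholm determinant. This function is nonnegative and concave, and
\begin{equation}\label{psiadd}
\Psi_\nu(M+G)\leq\Psi_\nu(M)+\nu^{-2}\tr G\qquad\text{for }G\geq0.
\end{equation}
We define the \textit{defect}
$$ \Delta_n(Q,\nu)=\big(\Psi_\nu(M_Q+G_n)-\E_n\Psi_\nu(M_{Q'})\big)+\nu^{-2}\tr G_n. $$
Both summands are nonnegative, the first by concavity and \eqref{submart}.

\begin{definition}
Let $\lambda,\eta\in(0,1)$. A cube $Q$ is \textit{$(\lambda,\eta)$-good} if
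$$ \Delta_n(Q,\lambda\vartheta^{-n/2})\leq\eta^2\vartheta^{n/2}\qquad\text{for all }n\geq1. $$
\end{definition}

The obvious bound $\nu^2\Psi_\nu(M_Q)\leq C$ suffices when $\delta$ is constant. For variable $\delta$ we need slightly more.

\begin{lemma}\label{decay}
There is $\beta\in(0,\frac12]$, depending only on the data, such that $\nu^2\Psi_\nu(M_Q)\leq C\nu^\beta$ for all cubes $Q$ and all $\nu>0$.
\end{lemma}
\begin{proof}
We may assume that $\nu<1$ and, by rescaling, that $\ell(Q)=1$. Given $t\in(0,1)$, choose a $t$-net in $Q$. It has at most $Ct^{-s_0}$ points, where $s_0$ depends only on the data. Let $P$ be the orthogonal projection onto the span of the values of $F$ on this net, and let $P^\perp=I-P$. Then $|P^\perp F|\leq t$ on $Q$.

Let $\chi$ be a $t^{-1}$-Lipschitz function with values in $[0,1]$ that equals $1$ within distance $t$ of $X\setminus Q$ and vanishes beyond distance $2t$. The map $\chi P^\perp F$ is $2$-Lipschitz on $Q$ and has the same boundary values as $P^\perp h_Q$. By minimality and \eqref{thin}, $\tr(P^\perp M_QP^\perp)\leq Ct^\kappa$.

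Fischer's determinant inequality now gives
$$ \Psi_\nu(M_Q)\leq\Psi_\nu(PM_QP)+\Psi_\nu(P^\perp M_QP^\perp)\leq Ct^{-s_0}\log(1+C\nu^{-2})+Ct^\kappa\nu^{-2}. $$
Hence $\nu^2\Psi_\nu(M_Q)\leq C(t^{-s_0}\nu+t^\kappa)$. Take $t=\nu^{1/(s_0+\kappa)}$.
\end{proof}

\begin{prop}\label{packing}
Let $Q_0\in\mathcal D_{k_0}$. For $\lambda\in\{2^{-1},2^{-2},\dots\}$, let $\mathcal I_\lambda$ be pairwise disjoint, possibly empty, intervals of integers $k\geq k_0$. Let $\mathcal F_\lambda$ be the set of cubes in $Q_0$ whose generation lies in $\mathcal I_\lambda$ and which are not $(\lambda,\eta)$-good. Then
$$ \sum_\lambda\lambda^2\sum_{Q\in\mathcal F_\lambda}\mu(Q)\leq C\eta^{-2}\mu(Q_0). $$
\end{prop}
\begin{proof}
All cubes in this proof lie in $Q_0$. Write $\lambda_n=\lambda\vartheta^{-n/2}$. A cube in $\mathcal F_\lambda$ satisfies
\begin{equation}\label{notgood}
\lambda^2\leq\eta^{-2}\sum_{n\geq1}\vartheta^{n/2}\lambda_n^2\,\Delta_n(Q,\lambda_n).
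\end{equation}
Put
$$ e_k=\sum_{Q\in\mathcal D_k}\mu(Q)\tr M_Q,\qquad p_k(\nu)=\sum_{Q\in\mathcal D_k}\mu(Q)\,\nu^2\Psi_\nu(M_Q). $$
By \eqref{submart}, the sequence $e_k$ is nondecreasing, and it is bounded by $C\mu(Q_0)$. By Lemma \ref{decay}, $0\leq p_k(\nu)\leq C\nu^\beta\mu(Q_0)$. By \eqref{submart} and \eqref{psiadd},
$$ \sum_{Q\in\mathcal D_k}\mu(Q)\,\nu^2\Delta_n(Q,\nu)\leq p_k(\nu)-p_{k+n}(\nu)+2(e_{k+n}-e_k). $$

Take $\nu=\lambda_n$, and sum first over $k\in\mathcal I_\lambda$ and then over $\lambda$. The $p$ terms telescope on each interval, and contribute at most
$$Cn\sum_\lambda\lambda_n^\beta\,\mu(Q_0)\leq Cn\,\vartheta^{-n/4}\mu(Q_0).$$
The intervals are disjoint, so the $e$ terms contribute at most $Cn\mu(Q_0)$. Insert these bounds in \eqref{notgood}. The series $\sum_n n\vartheta^{n/4}$ converges, which proves the proposition.
\end{proof}

\section{Obtaining approximate quotient maps}\label{quotient}

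In this section and the next, $Q$ is a $(\lambda,\eta)$-good cube and $B(x,r)$ is a ball with
\begin{equation}\label{position}
B(x,10Ar)\subseteq Q,\qquad r\leq\ell(Q)\leq C_0r,\qquad\text{where }C_0=\frac{10A}{c_0\vartheta}.
\end{equation}
Rescaling $d$ and $F$ by the same factor, we assume that $\ell(Q)=1$. Every smallness condition on $\eta$ will be independent of $\lambda$.

Let $\xi_1,\dots,\xi_m$ be orthonormal eigenvectors of $M_Q$, with eigenvalues $\sigma_i^2\geq\lambda^2$ and $\sigma_i>0$. Define
$$ \Phi=\big(\sigma_i^{-1}\langle h_Q,\xi_i\rangle\big)_{i=1}^m,\qquad\Lambda=\diag(\lambda^2/\sigma_i^2),\qquad T_s=s(\Lambda+sI)^{-1}\quad(s>0). $$
Then $\Phi\colon Q\to\R^m$ is harmonic, $[\Gamma(\Phi)]_Q=I$, and $0<\Lambda\leq I$. The matrix $T_s$ discounts the directions in which $\sigma_i$ is less than $\lambda/\sqrt s$.

\begin{lemma}\label{deviation}
For $n\geq1$ and $\tau=\vartheta^n$,
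$$ \E_n\big\|T_\tau^{1/2}\big([\Gamma(\Phi)]_{Q'}-I\big)T_\tau^{1/2}\big\|\leq C\sqrt m\,\eta\,\tau^{1/4}. $$
\end{lemma}
\begin{proof}
Put $\nu=\lambda\tau^{-1/2}$ and $\Delta=\Delta_n(Q,\nu)$, so that $\Delta\leq\eta^2\tau^{1/2}\leq1$. Let
$$ N=(M_Q+\nu^2I)^{-1/2},\qquad\bar N=(M_Q+G_n+\nu^2I)^{-1/2},\qquad S_{Q'}=\bar N(M_{Q'}+\nu^2I)\bar N. $$
By \eqref{submart}, $\E_nS_{Q'}=I$. The first summand of $\Delta$ therefore equals
$$ \E_n\big(\tr(S_{Q'}-I)-\log\det S_{Q'}\big). $$
For $t>0$ we have $t-1-\log t\geq c\min\{|t-1|,|t-1|^2\}$. Applying this to the eigenvalues of $S_{Q'}$ gives $\E_n\|S_{Q'}-I\|\leq C\sqrt\Delta$.

Next, $\|NG_nN\|\leq\nu^{-2}\tr G_n\leq\Delta$, so $\|N\bar N^{-1}\|^2=\|I+NG_nN\|\leq2$. The identity
$$ N(M_{Q'}-M_Q)N=N\bar N^{-1}(S_{Q'}-I)\bar N^{-1}N+NG_nN $$
now gives
\begin{equation}\label{Mclose}
\E_n\|N(M_{Q'}-M_Q)N\|\leq C\sqrt\Delta.
\end{equation}

Let $\Pi$ be the orthogonal projection onto the span of the $\xi_i$, which we identify with $\R^m$. Put $f=\Pi Nh_Q=T_\tau^{1/2}\Phi$ and $g=\Pi Nu_n$. Then
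$$\Pi NM_QN\Pi=T_\tau,\qquad\Pi NM_{Q'}N\Pi=[\Gamma(f+g)]_{Q'}.$$
Pointwise, $\|\Gamma(f+g)-\Gamma(f)\|\leq2|df||dg|+|dg|^2$. Moreover $[|df|^2]_Q\leq m$ and $[|dg|^2]_Q\leq\Delta$. By Cauchy--Schwarz and \eqref{Mclose}, we get $\E_n\|[\Gamma(f)]_{Q'}-T_\tau\|\leq C\sqrt{m\Delta}$, as required.
\end{proof}

We have $T_\tau\geq\frac\tau2I$, and $\mu(Q')/\mu(Q)$ is bounded below in terms of $n$ and the data. So, if $\eta$ is small in terms of $n$, $m$ and the data,
\begin{equation}\label{nearid}
\tfrac12I\leq[\Gamma(\Phi)]_{Q'}\leq2I\qquad\text{for every }Q'\in\mathcal C_n(Q).
\end{equation}

\begin{lemma}
If $\eta$ is small in terms of the data, then $M_Q$ has at most $C$ eigenvalues that are at least $\lambda^2$, counted with multiplicity.
\end{lemma}
\begin{proof}
By \eqref{vecosc}, $|\Phi-\Phi(x)|\leq C$ on $B(x,2r)$. By \eqref{cacc}, $\int_{B(x,r)}|d\Phi|^2\,d\mu\leq C\mu(Q)$. These constants do not depend on $m$. Fix $n$, depending only on the data, so that some $Q'\in\mathcal C_n(Q)$ lies in $B(x,r)$. If \eqref{nearid} holds, then $m/2\leq[|d\Phi|^2]_{Q'}\leq C_1$, with $C_1$ depending only on the data. Choose $\eta$ so that \eqref{nearid} holds for $m=\lfloor2C_1\rfloor+1$. Then there cannot be that many eigenvectors.
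\end{proof}

From now on the $\xi_i$ account for \textit{all} eigenvalues that are at least $\lambda^2$, and $m\leq C$. Put $\mathcal Av=\sum_i\sigma_iv_i\xi_i$. Then
\begin{equation}\label{Anorm}
\mathcal A\Phi=\Pi h_Q,\qquad\|\mathcal A\|\leq C,\qquad|\mathcal Av|=\lambda\,|\Lambda^{-1/2}v|.
\end{equation}

\begin{lemma}\label{approx}
There is a set $Z\subseteq Q$ with $\mu(Z)\leq C\eta^2\mu(Q)$ such that
$$ |F(y)-F(z)-\mathcal A(\Phi(y)-\Phi(z))|\leq C\lambda\qquad\text{for all }y,z\in B(x,2r)\setminus Z. $$
\end{lemma}
\begin{proof}
Goodness gives $[|du_n|^2]_Q=\tr G_n\leq\eta^2\lambda^2\vartheta^{-n/2}$, and $u_0=0$. On each $Q'\in\mathcal C_n(Q)$, the map $u_{n+1}-u_n$ belongs to $W_0(Q')$. So \eqref{friedrichs} gives
$$ \big[|u_{n+1}-u_n|^2\big]_Q^{1/2}\leq C\vartheta^n\cdot\eta\lambda\vartheta^{-n/4}. $$
By \eqref{friedrichs} again, $h_Q+u_n\to F$ in $L^2(Q)$. Summing over $n$ yields $[|F-h_Q|^2]_Q^{1/2}\leq C\eta\lambda$. Let $Z=\{|F-h_Q|>\lambda\}$. Finally, $\|(I-\Pi)M_Q(I-\Pi)\|\leq\lambda^2$, so by \eqref{vecosc} the oscillation of $(I-\Pi)h_Q$ on $B(x,2r)$ is at most $C\lambda$.
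\end{proof}

\begin{lemma}\label{LQ}
Let $0<\rho<r$, and let $\eta$ be small in terms of $\rho$ and the data. Then, with constants independent of $\rho$:
\begin{enumerate}[\normalfont (a)]
\item $cI\leq[\Gamma(\Phi)]_{B(y,t)}\leq CI$ for $y\in B(x,2r)$ and $\rho\leq t\leq5Ar$;
\item $|\Phi(y)-\Phi(z)|\leq C\max\{d(y,z),\rho\}$ for $y,z\in B(x,2r)$;
\item every point of $B(\Phi(x),cr)$ is within $C\rho$ of $\Phi(B(x,r))$.
\end{enumerate}
\end{lemma}
\begin{proof}
Choose $n$ so that the cubes of $\mathcal C_n(Q)$ have diameter less than $\rho/2$. Then (a) follows from \eqref{nearid} and doubling, and (b) follows from (a) and \eqref{vecosc}.

For (c), let $p\in\R^m$ and $y\in B(x,r)$, and put $a=|p-\Phi(y)|$. Let $t=c_1a$, and suppose that $\rho\leq t\leq r/A$. Apply \eqref{ascent} and (a) to the function $\langle\Phi,p-\Phi(y)\rangle$. Together with (b), this gives $y'\in B(y,At)$ with
$$ |p-\Phi(y')|^2\leq a^2-cta+Ct^2. $$
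For a suitable $c_1$, depending only on the data, the right side is at most $(1-c)a^2$. Start at $x$ and repeat this step until $a<\rho/c_1$. The lengths of the steps have sum at most $C|p-\Phi(x)|$. If $|p-\Phi(x)|<cr$, all the points therefore stay in $B(x,r)$.
\end{proof}

\section{Separation of points}\label{separation}

We keep the notation of Section \ref{quotient}. We now suppose also that $\lambda\leq\eta\delta$ for some $\delta\in(0,1]$, and that
\begin{equation}\label{separates}
|F(y)-F(z)|\geq\delta r\qquad\text{whenever }y,z\in B(x,2r)\text{ and }d(y,z)\geq\eps r.
\end{equation}
By Lemma \ref{approx} and \eqref{Anorm}, for small $\eta$,
\begin{equation}\label{weaksep}
|\Lambda^{-1/2}(\Phi(y)-\Phi(z))|\geq c\eta^{-1}-C\geq\eta^{-1/2}
\end{equation}
whenever $y,z\in B(x,2r)\setminus Z$ and $d(y,z)\geq\eps r$. Such pairs exist, because $X$ is connected and $Z$ is small. In particular $m\geq1$.

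Since $\Lambda$ may be arbitrarily small, \eqref{weaksep} is a very weak form of injectivity. The following proposition improves it to a bound that does not involve $\Lambda$.

\begin{prop}\label{lower}
There is $K\geq2$, depending only on the data, such that the following holds if $\eta$ is small in terms of $\eps$ and the data. Whenever $y_1,y_2\in B(x,r)$ and $d(y_1,y_2)\geq3\eps r$,
$$ |\Phi(y_1)-\Phi(y_2)|\geq\frac{d(y_1,y_2)}{3K}. $$
\end{prop}

For $0<s\leq1$, put
$$ q_s=(\Lambda+sI)^{-1/2}\Phi,\qquad\Gamma_s=s\,\Gamma(q_s)=T_s^{1/2}\Gamma(\Phi)T_s^{1/2}. $$
The matrix $\Gamma_s$ need not be close to $T_s$ at any point. We first show that it is close on average.

\begin{lemma}\label{averaging}
Let $w\colon X\to[0,1]$ be Lipschitz and vanish outside $B(x,2r)$. Let $\Xi$ be a $1$-Lipschitz function from $\R^m$ to $m\times m$ matrices, with $\|\Xi\|\leq1$. If $\eta$ is small in terms of the data, then for $0<s\leq1$,
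$$ \left|\int w\,\tr\big((\Gamma_s-T_s)\,\Xi(q_s)\big)\,d\mu\right|\leq C(1+\LIP(w))\sqrt\eta\,s^{1/4}\mu(Q). $$
\end{lemma}
\begin{proof}
Choose $n$ such that $\tau=\vartheta^n$ satisfies $\vartheta\sqrt\eta\,s<\tau\leq\sqrt\eta\,s$. For $Q'\in\mathcal C_n(Q)$, put $\alpha(Q')=\|[\Gamma_s]_{Q'}-T_s\|$. The matrices $T_s$ and $T_\tau$ are diagonal and $T_s\leq(s/\tau)T_\tau$. So Lemma \ref{deviation} gives
$$ \E_n\alpha(Q')\leq C(s/\tau)\,\eta\,\tau^{1/4}\leq C\sqrt\eta\,s^{1/4}. $$

Let $\omega(Q')\leq2$ be the oscillation of $w\,\Xi(q_s)$ on $Q'$. It vanishes unless $Q'$ meets $B(x,2r)$. In that case, \eqref{vecosc} gives
$$ \omega(Q')\leq C\tau\Big(\LIP(w)+s^{-1/2}\big[|d\Phi|^2\big]_{B'}^{1/2}\Big), $$
where $B'\subseteq Q$ is a ball of radius $C\tau$ centred in $Q'$. These balls have bounded overlap, and $[|d\Phi|^2]_Q=m$. Hence
$$\E_n\omega(Q')\leq C(1+\LIP(w))\sqrt\eta\,s^{1/2}.$$

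On each $Q'$, replace $w\,\Xi(q_s)$ by its value at one point of $Q'$. Since $\Gamma_s\geq0$ and $[\tr\Gamma_s]_{Q'}\leq m(1+\alpha(Q'))$, the integral over $Q'$ is at most
$$ C\mu(Q')\big(\alpha(Q')+\omega(Q')(1+\alpha(Q'))\big)\leq C\mu(Q')\big(\alpha(Q')+\omega(Q')\big) $$
in absolute value. Now sum over $Q'$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{lower}]
We will choose constants $b\geq1$, $a\geq1$ and an integer $K\geq2b$, in this order, depending only on the data. The constants $C$ and $c$ do not depend on them. We write $o(1)$ for a quantity that tends to zero with $\eta$, uniformly when $\eps$, $a$, $b$, $K$ and the data are fixed.

Put $R=d(y_1,y_2)/(3K)$ and $B_i=B(y_i,KR)$. These two balls lie in $B(x,2r)$, at distance at least $\eps r$ from each other. We use Lemma \ref{LQ} with $\rho=\eps/(C_0K)\leq R$.

\smallskip
\textit{Step 1: a separating function.} Let $U\subseteq\R^m$ be the open $\frac12\eta^{-1/2}$-neighbourhood of $\Phi(B_1\setminus Z)$ in the norm $|\Lambda^{-1/2}\cdot|$. Let $\zeta$ be a standard Gaussian vector in $\R^m$, and put
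$$ \phi_s(p)=\mathbb P\big(p+(\Lambda+sI)^{1/2}\zeta\in U\big),\qquad s\geq0. $$
By \eqref{weaksep} and Chebyshev's inequality,
\begin{equation}\label{start}
\phi_0\circ\Phi\leq C\eta\ \text{ on }B_2\setminus Z,\qquad1-\phi_0\circ\Phi\leq C\eta\ \text{ on }B_1\setminus Z.
\end{equation}

We have $\partial_s\phi_s=\frac12\tr\nabla^2\phi_s$. Write $\phi_s(p)=\psi_s((\Lambda+sI)^{-1/2}p)$. Then $\psi_s$ is the convolution of an indicator function with the standard Gaussian density, so its derivatives of order at most three are bounded by $C$. Its gradient is the expectation of $\zeta$ over an event of probability $\psi_s$. Splitting this event according to whether $|\zeta|\leq a$ gives
\begin{equation}\label{loggrad}
|\nabla\psi_s|\leq a\psi_s+Ce^{-a^2/4}.
\end{equation}

\textit{Step 2: a differential inequality.} Put
$$ w=\big(e^{-d(\cdot,y_2)/R}-e^{-K}\big)_+,\qquad V=\mu(B(y_2,R)),\qquad g(s)=\frac1V\int w\,\phi_s(\Phi)\,d\mu. $$
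Then $w\geq c$ on $B(y_2,R)$, and $|dw|\leq CR^{-1}(w+e^{-K}1_{B_2})$ almost everywhere. By doubling and Lemma \ref{LQ}(a), applied to the balls $B(y_2,jR)$ for $1\leq j\leq K$,
\begin{equation}\label{weights}
\int w\,(1+|d\Phi|^2)\,d\mu\leq CV,\qquad e^{-K}\int_{B_2}(1+|d\Phi|^2)\,d\mu\leq Ce^{-K/2}V.
\end{equation}
The ratio $\mu(Q)/V$ is bounded in terms of $\eps$, $K$ and the data. So $g(0)=o(1)$, by \eqref{start} and the bound on $\mu(Z)$.

For $0<s\leq1$, the heat equation gives
$$ 2Vg'(s)=\frac1s\int w\,\tr\big(T_s\nabla^2\psi_s(q_s)\big)\,d\mu. $$
The components $q_{s,i}$ of $q_s$ are harmonic. Testing them against $w\,\partial_i\psi_s(q_s)\in W_0(Q)$ and summing over $i$, we get
$$ \frac1s\int w\,\tr\big(\Gamma_s\nabla^2\psi_s(q_s)\big)\,d\mu=-\sum_i\int\partial_i\psi_s(q_s)\,\langle dw,dq_{s,i}\rangle\,d\mu. $$
Compare these two identities using Lemma \ref{averaging}, with $\Xi=c\nabla^2\psi_s$. Since $|dq_s|\leq s^{-1/2}(1+\tr\Gamma_s)$, we obtain
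$$ g'(s)\leq o(1)\,s^{-3/4}+\frac1{V\sqrt s}\int|dw|\,|\nabla\psi_s(q_s)|\,(1+\tr\Gamma_s)\,d\mu. $$
By \eqref{loggrad} and the bound $|\nabla\psi_s|\leq C$,
$$ |dw|\,|\nabla\psi_s(q_s)|\leq CR^{-1}\big(a\,w\,\psi_s(q_s)+e^{-a^2/4}w+e^{-K}1_{B_2}\big). $$
The last two terms are handled by \eqref{weights}, because $\tr\Gamma_s\leq|d\Phi|^2$. For the first, Lemma \ref{averaging} with $\Xi=c\,\psi_sI$ gives
$$ \frac1V\int w\,\psi_s(q_s)(1+\tr\Gamma_s)\,d\mu\leq(1+m)\,g(s)+o(1). $$
Altogether,
\begin{equation}\label{ode}
g'(s)\leq\frac{C}{R\sqrt s}\Big(a\,g(s)+e^{-a^2/4}+e^{-K/2}\Big)+o(1)\,s^{-3/4}.
\end{equation}

\textit{Step 3: conclusion.} Let $t=b^2R^2$. Then $t\leq1$, since $K\geq2b$. Gr\"onwall's inequality and \eqref{ode} give
$$ g(t)\leq e^{Cab}\Big(Cb\,\big(e^{-a^2/4}+e^{-K/2}\big)+o(1)\Big). $$
For a given $b$, we make this as small as we please by choosing $a$ large, then $K$ large, and then $\eta$ small. Since $w\geq c$ on $B(y_2,R)$, we can thus find $z_2\in B(y_2,R)$ with $\phi_t(\Phi(z_2))\leq\frac14$. The same argument applies to $y_1$ and the complement of $U$. It gives $z_1\in B(y_1,R)$ with $\phi_t(\Phi(z_1))\geq\frac34$.

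The function $\phi_t$ is $Ct^{-1/2}$-Lipschitz, so $|\Phi(z_1)-\Phi(z_2)|\geq cbR$. By Lemma \ref{LQ}(b),
$$ |\Phi(y_1)-\Phi(y_2)|\geq(cb-C)R. $$
We choose $b$ at the outset so that $cb-C\geq1$.
\end{proof}

\section{Proofs of Theorems \ref{main} and \ref{distortion}}\label{mainproof}

\subsection{Proof of Theorem \ref{main}}

We first claim that, for $\eta$ small in terms of $\eps$ and the data, the assumptions of Section \ref{separation} imply alternative (i). Apply Lemma \ref{LQ} with $\rho$ a small multiple of $\eps$. Parts (b) and (c), together with Proposition \ref{lower}, show that $\Phi$ gives $(L,\eps)$-coordinates on $B(x,r)$, with $L$ depending only on the data. Here we take $L\geq3K$, so that the lower bound is trivial when $d(y,z)<3\eps r$.

For small $\eta$, every point of $B(x,r)$ is within $\rho$ of a point outside $Z$. By Lemma \ref{approx} and Lemma \ref{LQ}(b), the error in (i) is then at most $C(\lambda+\rho)\leq C(\eta+\rho)\leq\eps r$. This proves the claim. Fix such an $\eta<1$.

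For $r>0$, let $k(r)$ be the largest integer $k$ with $c_0\vartheta^k\geq10Ar$. Let $\lambda(r)$ be the largest integer power of $2$ that is at most $\eta\delta(r)$, with $\lambda(r)=0$ if $\delta(r)=0$. Call a generation $k$ \textit{steady} if $\lambda(r)$ is constant on $\{r:k(r)=k\}$. Let $\mathcal B$ consist of the pairs $(x,r)$, with $0<r<\diam X$, for which one of the following holds:
\begin{enumerate}[(1)]
\item $\delta(r)=0$, or the generation $k(r)$ is not admissible or not steady;
\item condition (1) fails, and $x$ lies in a cube of generation $k(r)$, in one of the systems, that is not $(\lambda(r),\eta)$-good.
\end{enumerate}

Suppose that $(x,r)\notin\mathcal B$. By \eqref{adjacent}, there is a $(\lambda(r),\eta)$-good cube satisfying \eqref{position}. If (ii) fails, then \eqref{separates} holds with $\delta=\delta(r)$, and the claim gives (i).

It remains to prove \eqref{carleson}. The radii $r<\diam X$ whose generation is not admissible form a set of bounded $dr/r$ measure. By monotonicity, each value of $\lambda(r)$ occurs in at most two generations that are not steady. Also $\delta(r)\leq2\lambda(r)/\eta$ and $\lambda(r)\leq\eta$. So the pairs of type (1) contribute at most $C\mu(B(x_0,R))$.

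By monotonicity again, the steady generations with a given value of $\lambda$ form an interval, and these intervals are disjoint. In each system, apply Proposition \ref{packing} to the cubes $Q_0$ that meet $B(x_0,R)$ and belong to the first admissible generation $k_0\geq k(R)$. These cubes lie in $B(x_0,CR)$. Hence the pairs of type (2) contribute at most $C\eta^{-4}\mu(B(x_0,R))$. \qed

\subsection{Proof of Theorem \ref{distortion}}

From here on, constants may depend on $X$, and $L$ is the constant of Theorem \ref{main}.

\begin{lemma}\label{noflat}
If no weak tangent of $X$ is a normed space, then there is $\eps\in(0,\frac14]$ such that no ball of radius less than $\diam X$ is $(L,\eps)$-flat. If $X$ is unbounded and no weak tangent at infinity is a normed space, the same holds for balls of radius at least $1/\eps$.
\end{lemma}
\begin{proof}
Otherwise there are $(L,\eps_j)$-flat balls $B(x_j,r_j)$ with $\eps_j\to0$, and with $r_j\to\infty$ in the second case. Rescale them and pass to a subsequence along which the spaces and the coordinates converge. We obtain a weak tangent $Y$ with an open subset bi-Lipschitz equivalent to a ball in $\R^m$. As in \cite{Da15}, Kirchheim's metric differentiation theorem \cite{Ki94} shows that some tangent of $Y$ is an $m$-dimensional normed space. By a diagonal argument this tangent is a weak tangent of $X$, at infinity in the second case.
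\end{proof}

Let $\eps$ be given by the lemma, and let $N$ be a $\rho$-net in $B(x_0,R)$. Suppose that $f\colon N\to H$ satisfies $d(y,z)/D\leq|f(y)-f(z)|\leq d(y,z)$. By the extension theorem for doubling spaces \cite{LeN05}, $f$ extends to a $C_2$-Lipschitz map $F\colon X\to H$, where $C_2\geq1$ depends only on the data. For $y,z\in B(x_0,R)$,
$$ |F(y)-F(z)|\geq\frac{d(y,z)-2\rho}{D}-2C_2\rho. $$
This is at least $d(y,z)/(2D)$ once $d(y,z)\geq8C_2D\rho$.

Apply Theorem \ref{main} to $F/C_2$, with the constant function $\delta=\eps/(2C_2D)$. If $x\in B(x_0,R/2)$ and $8C_2D\rho/\eps\leq r\leq R/4$, then both alternatives fail, so $(x,r)\in\mathcal B$. By \eqref{carleson},
$$ \log\frac{\eps R}{32\,C_2D\rho}\leq CD^2. $$
Hence $\log(R/\rho)\leq CD^2$, which is the lower bound.

For the upper bound we recall the standard construction. Let $N_j$ be a $2^{j-1}$-net in $X$, and define $F_j\colon X\to\ell^2(N_j)$ by
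\begin{equation}\label{assouad}
F_j(y)=\big((2^j-d(y,p))_+\big)_{p\in N_j}.
\end{equation}
By doubling, $F_j$ is $C$-Lipschitz. Also $|F_j(y)-F_j(z)|\geq d(y,z)/8$ when $2^{j+1}\leq d(y,z)<2^{j+2}$. Take the direct sum of the $F_j$ over the at most $C\log(R/\rho)$ values of $j$ that occur for pairs of points of $N$. \qed

\section{Additional corollaries}\label{additional}

\subsection{Compression rates}

The sufficiency in the next result holds in all doubling spaces and is known; see \cite{Te08}. Necessity was proved for the Heisenberg group in \cite{LN14}.

\begin{cor}\label{compression}
Let $X$ be a PI space, none of whose weak tangents is a normed space. Let $J\subseteq(0,\diam X)$ be an interval, and let $\theta\colon J\to(0,1]$ be monotone. There is a Lipschitz map $F$ from $X$ to Hilbert space with
$$ |F(y)-F(z)|\geq\theta(d(y,z))\,d(y,z)\qquad\text{whenever }d(y,z)\in J $$
if and only if $\int_J\theta(t)^2\,\frac{dt}t<\infty$.
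\end{cor}
\begin{proof}
Suppose that $F$ exists and is $C_3$-Lipschitz, with $C_3\geq1$. Take $\eps$ from Lemma \ref{noflat}, and let $J'=\{r:[\eps r,4r]\subseteq J\}$. On $J'$ put
$$\delta(r)=\eps C_3^{-1}\min\{\theta(\eps r),\theta(4r)\},$$
and extend $\delta$ monotonically. For $r\in J'$ and every $x$, both alternatives of Theorem \ref{main} fail for $F/C_3$. Thus \eqref{carleson} gives $\int_{J'}\delta(r)^2\,dr/r<\infty$. The part of $J$ that this omits has finite $dt/t$ measure, so the integral of $\theta^2$ converges.

Conversely, let $\theta_j$ be the supremum of $\theta$ on $J\cap[2^{j+1},2^{j+2})$, or $0$ if that set is empty. By monotonicity, $\sum_j\theta_j^2<\infty$. Take $F=\bigoplus_j8\theta_j(F_j-F_j(x_0))$, with $F_j$ as in \eqref{assouad}.
\end{proof}

\subsection{Graphs}

\begin{cor}
Let $G$ be an infinite connected graph of bounded degree whose counting measure is doubling and satisfies the discrete $2$-Poincar\'e inequality. If no weak tangent of $G$ at infinity is a normed space, then every ball of radius $R\geq2$ has Hilbert distortion comparable to $\sqrt{\log R}$.
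\end{cor}
\begin{proof}
The associated metric graph, with length measure, is a PI space. Repeat the proof of Theorem \ref{distortion} with $\rho=1$. That proof uses only radii $r\geq1/\eps$, so the second part of Lemma \ref{noflat} suffices.
\end{proof}

By Pansu's description of asymptotic cones \cite{Pa83}, this applies to Cayley graphs of groups of polynomial growth that are not virtually abelian. It recovers the Hilbert case of the distortion bound in \cite{Ry22}.

\subsection{Embedding and uniform rectifiability}

Azzam \cite{Az21} proved that an Ahlfors $n$-regular subset of Euclidean space with an $n$-Poincar\'e inequality is uniformly rectifiable. For the exponent $2$, we can allow infinite-dimensional ambient spaces. The Carleson estimate below does not require Ahlfors regularity.

\begin{cor}
Let $X$ be a PI space with $c_2(X)<D$. For $0<\eps\leq\frac14$, the pairs $(x,r)$ with $r<\diam X$ for which $B(x,r)$ is not $(L,\eps)$-flat lie in a Carleson set with constant $C_\eps\eps^{-2}D^2$. If $X$ is also Ahlfors $s$-regular, then $s$ is an integer and $X$ is uniformly rectifiable.
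\end{cor}
\begin{proof}
Let $F$ satisfy $d(y,z)/D\leq|F(y)-F(z)|\leq d(y,z)$, and take $\delta=\eps/D$ in Theorem \ref{main}. Alternative (ii) never holds, which proves the first statement.

Now let $X$ be Ahlfors $s$-regular, let $\eps$ be small in terms of $L$ and $D$, and let $(x,r)\notin\mathcal B$. Given $v\in\R^m$ with $|v|=r/(2L)$, choose $y\in B(x,r)$ with $|\Phi(y)-\Phi(x)-v|\leq\eps r$. Then $d(x,y)\geq r/(2L^2)-2\eps r$. Hence (i) gives $|\mathcal Av|\geq|v|/(2LD)$.

Put $t=r/(2L^2D)$. By (i) and the last bound, each point of $F(X)\cap B(F(x),t)$ is within $\eps r$ of the $m$-plane $F(x)+\mathcal A(\R^m)$. Likewise, each point of that plane in $B(F(x),t)$ is within $(L+1)\eps r$ of $F(X)$. For small $\eps$, comparing the sizes of nets gives $m=s$.

Since $\eps$ is arbitrary, $F(X)$ satisfies the bilateral weak geometric lemma. Bate, Hyde and Schul \cite{BHS23} proved that every Ahlfors regular metric space satisfying this condition is uniformly rectifiable.
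\end{proof}

\end{document}
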